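# Passive scalar convection in a 2D nonlinear velocity field with arbitrary time correlations: Sharp asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** A passive scalar in a smooth, exponentially mixing 2D flow is studied without linearizing the velocity. We prove that the constant in Batchelor's law is the inverse Lyapunov exponent and that the histogram of a single snapshot is asymptotically Gaussian. The Gaussian law for the fluctuations of the scalar variance is derived together with its parameters. All results hold for the randomly forced Navier–Stokes equations.

## Definition of the model

A scalar $\omega$ stirred by an incompressible flow $u$ on the unit 2D torus and fed by a large-scale source obeys

$$\partial_t\omega+u\cdot\nabla\omega=\kappa\nabla^2\omega+\sum_\alpha\phi_\alpha(x)\dot\beta_\alpha(t),\qquad \kappa\ge0. \tag{1}$$

The $\phi_\alpha$ are finitely many smooth functions with zero mean. The $\beta_\alpha$ are Wiener processes, independent of one another and of $u$. We put $P(x)=\sum_\alpha\phi_\alpha^2(x)$, so that $P_2=\int P\,dx$ is the input rate of the squared scalar.

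Equation (1) is solved along the backward trajectories

$$dX=-u(X,-t)\,dt+\sqrt{2\kappa}\,dB, \tag{2}$$

where $B$ is an independent planar Wiener process. Let $X^\kappa_{s,t}$ be the area-preserving map taking the position at time $-s$ to that at time $-t$, and let $X^\kappa_t=X^\kappa_{0,t}$. We drop the superscript when $\kappa=0$, and write $W_t=\nabla X_t$. A blob $\phi$ of age $t$ and the steady state are

$$f^\kappa_t(x)=E_B\,\phi(X^\kappa_t(x)),\qquad \omega=\sum_\alpha\int_0^\infty f^\kappa_{\alpha,t}\,d\beta_\alpha(t). \tag{3}$$

The scalar is observed with resolution $\ell\ge0$ through $A_\ell g(x)=E_v\,g(x+\ell v)$, where $v$ is a standard Gaussian vector. For a given flow, $A_\ell\omega(x)$ is Gaussian with a variance $Q(x)$, which is the source-averaged pair correlator smeared over distances $\ell$. This variance and the large parameter of the problem are

$$Q(x)=\sum_\alpha\int_0^\infty\big[A_\ell f^\kappa_{\alpha,t}(x)\big]^2dt,\qquad n=\ln\frac1{\max(\ell,\sqrt\kappa)}. \tag{4}$$

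Brackets $\langle\dots\rangle$ and probabilities refer to all the randomness, including a uniformly distributed point $x$. We write $\|g\|$ and $\|g\|_{-1}$ for the $L^2$ and $H^{-1}$ norms. Two assumptions are made throughout.

**(A)** The field $u$ is stationary and ergodic in time, and $U=\|\nabla u\|_\infty+\|\nabla\nabla u\|_\infty$ has a finite mean. Moreover, $t^{-1}\ln\|W_t\|$ tends in probability to a constant $\lambda>0$.

**(B)** There is $\gamma>0$ such that, for every smooth $\phi$ with zero mean and uniformly in small $\kappa\ge0$,

$$\langle\|f^\kappa_t\|_{-1}^2\rangle\le C_\phi e^{-\gamma t}. \tag{5}$$

No Gaussianity, isotropy or Markov property of $u$ is required.

To state a third assumption, call a time interval of length $\tau$ a *block*. Let $M$ and $M'$ be the Jacobian matrices of two consecutive blocks along a trajectory with $\kappa=0$. Given $\varepsilon>0$, the pair of blocks is *good* for this trajectory if

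$$\int_{\rm pair}U\,dt\le\Gamma\tau,\qquad \|M\|,\|M'\|\le e^{(\lambda+\varepsilon/4)\tau},\qquad\|M'M\|\ge e^{2(\lambda-\varepsilon/4)\tau}, \tag{6}$$

where $\Gamma=2\langle U\rangle+1$. The probability $p(\tau)$ that (6) fails does not depend on the position of the pair, and it tends to zero by (A). The finer results need

**(C)** For every $\varepsilon$, $p(\tau)$ decays faster than any power of $\tau$.

Batchelor [1] found the logarithmic growth of the variance for a constant strain. Chertkov, Fyodorov and Kolokolov [2] replaced $u$ by a linear strain that is white in time. They showed that the finite-time Lyapunov exponent is Gaussian, with mean $D$ and variance $D/t$, and deduced with logarithmic accuracy a Gaussian peak of $Q$ at $P_2n/D$. The theory was extended to finite correlation times in [3]. In [4] the scalar was expressed through the time at which a blob reaches the diffusive scale. Related nonrigorous treatments are [5,6].

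The linearization behind [1–4] fails when a separation reaches the size of the box. It therefore cannot tell whether a folded blob later returns variance to the observed scales. The sharp dissipation time is known rigorously for linear automorphisms of the torus [7]. For nonlinear flows, Bedrossian, Blumenthal and Punshon-Smith [8] proved that the cumulative spectrum lies between two different multiples of $\ln N$. Later work treats annuli [9] and deterministic sources [10,11], again up to constants. We know of no proof, for a nonlinear flow, of the value of the constant or of Gaussianity.

In this paper we prove the following statements as $n\to\infty$.

**I.** *Under (A) and (B), a blob is unaffected by smoothing and diffusion up to the age $n/\lambda$ and is invisible afterwards:*

$$\int_0^\infty\big\langle|A_\ell f^\kappa_t-\theta(n/\lambda-t)f_t|^2\big\rangle\,dt=o(n), \tag{7}$$

*where $\theta$ is the step function. Consequently,*

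$$\Big\langle\Big|Q-\frac{P_2}{\lambda}n\Big|\Big\rangle=o(n),\qquad\sum_{|k|\le N}\langle|\omega_k|^2\rangle=\Big(\frac{P_2}{\lambda}+o(1)\Big)\ln N, \tag{8}$$

*the latter for $N\to\infty$ with $N\le\kappa^{-1/2}$. The spatial histogram of one realization of $A_\ell\omega/\sqrt{P_2n/\lambda}$ converges in probability to the standard Gaussian law.*

**II.** *Under (A)–(C), let $T(x)=\inf\{t:\|W_t(x)\|\ge e^n\}$. Then for every $\delta>0$,*

$$\Big\langle\Big|Q(x)-\int_0^{T(x)}P(X_t(x))\,dt\Big|\Big\rangle=O(n^\delta). \tag{9}$$

**III.** *Suppose in addition that $P$ is constant and that $(\ln\|W_t\|-\lambda t)/\sqrt t$ has a centered Gaussian limit with variance $\Delta$. Then $(Q-P_2n/\lambda)/\sqrt n$ has a centered Gaussian limit with variance $P_2^2\Delta/\lambda^3$.*

The values of these parameters are those suggested by the linear theory [2–4]. What is new is that they are exact for the nonlinear problem, with the relation (9) holding point by point in each realization. All assumptions on the flow are checked for the Navier–Stokes equations in the last section.

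Our method follows the local Fourier content of a blob. Wave packets were used heuristically in [5], and pseudodifferential operators were applied to random mixing in [12]. Inequality (11) below is a variant of the cone criterion [13] and of the avalanche principle [14]. It replaces any independence between successive blocks.

## Local Fourier representation for the variance of a blob

From now on $\tau$ is large, $\varepsilon\le\lambda/10$ and $\Lambda=e^{10\Gamma\tau}$. In a power $\Lambda^C$ the exponent is an absolute constant. Let $b$ be the largest increment of $B$ within a block. Then $b\le\Lambda$, except with probability $O(e^{-\Lambda})$.

The first condition in (6) and Gronwall's inequality give three facts within a block.

(a) The maps $X^\kappa$ and their inverses have first and second derivatives bounded by $\Lambda$.

(b) Consider a noisy trajectory and a noiseless one, initially separated by $d$. Their positions and their Jacobians differ by at most $\Lambda(|d|+\sqrt\kappa\,b)$.

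(c) At the end of the block their separation is

$$Md+\zeta+r,\qquad|\zeta|\le\Lambda\sqrt\kappa\,b,\qquad|r|\le\Lambda(|d|+\sqrt\kappa\,b)^2. \tag{10}$$

Here $\zeta=\sqrt{2\kappa}\int\nabla X_{s,\rm end}\,dB(s)$ is the linear response to the noise.

For a unimodular $2\times2$ matrix one has $|M^T\xi^\perp|=|M^{-1}\xi|$. Inserting $1=\xi\xi^T+\xi^\perp\xi^{\perp T}$ between $M'$ and $M$, with $|\xi|=1$, gives

$$\|M'M\|\le\|M\|\,|M'\xi|+\|M'\|\,|M^{-1}\xi|.$$

For a good pair and every vector $\xi$, it follows that

$$\max\big(|M'\xi|,|M^{-1}\xi|\big)\ge e^{(\lambda-\varepsilon)\tau}|\xi|,\qquad\|M\|,\|M'\|\le e^{(\lambda+\varepsilon)\tau}. \tag{11}$$

There is a spare factor $e^{\varepsilon\tau/4}$ here. By (b), (11) therefore holds for the noisy Jacobians too, provided $b\le\Lambda$ and $\sqrt\kappa\le\Lambda^{-6}$.

The aim of this section is the following estimate. *For any $\eta\in(0,1)$ and $K$ there are $\varepsilon,J,c>0$ such that*

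$$\langle|A_\rho f^\kappa_t|^2\rangle\le\mathcal E(t)\equiv C\big[p(t/J)+e^{-ct}\big]\quad\text{if}\quad\rho\ge e^{-(1-\eta)\lambda t},\ \ \sqrt\kappa\le e^{-t/K}. \tag{12}$$

Let $g$ be a bounded function. To a symbol $a(x,k)=\exp[-k\cdot\Sigma(x)k/2]$ we assign the number

$$[a]_g=\int dx\,g(x)\,E_v\,g\big(x+\Sigma(x)^{1/2}v\big). \tag{13}$$

We extend this definition linearly, with $[1]_g=\|g\|^2$. For constant $\Sigma$ it gives $\sum_ka(k)|g_k|^2$.

Every nonzero $\Sigma$ below has, for some level $y$, eigenvalues between $\Lambda^{-C}e^{-2y}$ and $\Lambda^Ce^{-2y}$ and Lipschitz constant at most $\Lambda^Ce^{-2y}$. Two rules then hold with an error $O(\Lambda^Ce^{-y/2})$. They are elementary versions of Egorov's theorem and Gårding's inequality.

*Transport.* If $Z$ is the map of a block, then

$$[a(x,k)]_{g\circ Z}=[a(Z^{-1}x,\nabla Z^Tk)]_g+\text{error}, \tag{14}$$

with $\nabla Z$ evaluated at $Z^{-1}x$.

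To see this, let $G$ be the Gaussian density with covariance $\Sigma(x)$. Since $Z$ preserves area, the vector $Z(x+\Sigma^{1/2}v)-Z(x)$ has density $q_1(z)=G(Z^{-1}(Z(x)+z)-x)$. Its linearization has density $q_2(z)=G((\nabla Z)^{-1}z)$. The two arguments of $G$ differ by at most $\Lambda|z|^2$. Hence

$$\int|q_1-q_2|\le2\int q_2\,|\ln(q_1/q_2)|\le\Lambda^Ce^{-y},$$

and the substitution $x\to Z^{-1}x$ gives (14).

*Positivity.* Suppose a finite combination of symbols satisfies $a(x,k)\ge0$ for all $k$ and all $x$ outside a set of area $p'$. Then $[a]_g\ge-Cp'-\text{error}$.

To see this, cut the torus into squares of side about $e^{-y/2}$. The squares contained in the exceptional set contribute at least $-Cp'$. In any other square $S$, freeze the covariances at a non-exceptional point $x_S$ and replace $g$ by $g1_S$. Freezing changes the Gaussian laws by $\Lambda^Ce^{-y/2}$ in total variation. The probability of leaving $S$, averaged over $x\in S$, obeys the same bound. What remains is $(2\pi)^{-2}\int a(x_S,k)|\widehat{g1_S}(k)|^2d^2k\ge0$.

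We now divide $[0,t]$ into $J$ blocks, so that $\tau=t/J$, and fix the noise $B$. The blob at age $j\tau$ is $g_j=\phi\circ X^\kappa_{t-j\tau,t}$. It satisfies $g_{j+1}=g_j\circ Z_j$, where $Z_j$ is a block map.

A wave vector $k$ at the point $x$ and age $j\tau$ has the successor $k_+=M^Tk$ and the predecessor $k_-=(M')^{-T}k$. Here $M=\nabla Z_j(Z_j^{-1}x)$ and $M'=\nabla Z_{j-1}(x)$. Put $\sigma=(\lambda-4\varepsilon)\tau$ and $G_y(k)=\exp(-|k|^2e^{-2y}/2)$, and define

$$F_j(y)=[G_y(k)]_{g_j},\qquad D_j(y)=\big[G_y(k_+)\big(1-G_{y-\sigma}(k)\big)\big]_{g_j}. \tag{15}$$

Thus $F_j(y)$ is the variance carried by $\ln|k|\lesssim y$. The quantity $D_j$ measures the part that falls behind a level moving with speed $\lambda-4\varepsilon$.

We use only levels $y\ge y_0=C_0\ln\Lambda$. The absolute constant $C_0$ is taken so large that the errors in both rules, and also $e^{\sigma-y_0}$, are $O(1/\Lambda)$. The inequalities below are averaged over $u$ and $B$. Realizations violating the first condition in (6), or $b\le\Lambda$, contribute $O(\mathcal E)$, because all the forms are bounded.

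We have $G_y(k_+)\le G_{y-\sigma}(k)+G_y(k_+)(1-G_{y-\sigma}(k))$. The two rules therefore give

$$\langle F_{j+1}(y)\rangle\le\langle F_j(y-\sigma)\rangle+\langle D_j(y)\rangle+O(\mathcal E). \tag{16}$$

The main point is that variance which falls behind must already have been falling behind one block earlier. Precisely, for a good pair and all $k$,

$$G_y(k_+)\big(1-G_{y-\sigma}(k)\big)\le e^{-\varepsilon\tau}+5\sum_{y'\in\{y,\,y+2\sigma\}}G_{y'}(k)\big(1-G_{y'-\sigma}(k_-)\big).$$

Indeed, the left side is at most $e^{-\varepsilon\tau}$ unless $\ln|k_+|\le y+\varepsilon\tau$ and $\ln|k|\ge y-\sigma-\varepsilon\tau$. In the remaining case $|k_+|\le e^{(\lambda-2\varepsilon)\tau}|k|$. Then (11), applied to $\xi=k^\perp$, forces $|k_-|\ge e^\sigma|k|$.

In that case we also have $\ln|k|\le y+(\lambda+2\varepsilon)\tau$, so $\ln|k|$ lies in $[y-2\sigma,y+2\sigma]$. One of the two values of $y'$ therefore satisfies $\ln|k|\le y'\le\ln|k|+2\sigma$. The corresponding term of the sum is at least $e^{-1/2}(1-e^{-1/2})>1/5$, which proves the inequality.

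We apply positivity to this inequality, and use (14) to move its right side to the previous age. The result is

$$\langle D_j(y)\rangle\le5\langle D_{j-1}(y)\rangle+5\langle D_{j-1}(y+2\sigma)\rangle+O(\mathcal E). \tag{17}$$

The fresh blob is smooth, so by positivity

$$\langle D_0(y)\rangle\le[1-G_{y-\sigma}]_\phi+O(\mathcal E)\le e^{2(\sigma-y)}\|\nabla\phi\|^2+O(\mathcal E)=O(\mathcal E).$$

Since $J$ is fixed, (17) yields $\langle D_j(y)\rangle=O(\mathcal E)$ for all $j<J$ and $y\ge y_0$.

Mixing is needed only to start the recursion (16). Choose $j_0$ with $\gamma j_0\tau\ge2y_0+\ln\Lambda$. This integer does not depend on $\tau$, $\varepsilon$ or $J$. Take $J$ so large that $e^{-t/K}\le\Lambda^{-j_0-6}$. By (b), $g_{j_0}$ then differs from its noiseless version by $O(1/\Lambda)$.

Since $G_y(k)\le e^{2y}/|k|^2$, (5) at $\kappa=0$ gives $\langle F_{j_0}(y_0)\rangle=O(\mathcal E)$. Iterating (16), we obtain

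$$\langle F_J(y_0+(J-j_0)\sigma)\rangle=O(\mathcal E).$$

For small $\varepsilon$ and large $J$ this level exceeds $(1-\eta)\lambda t$. Finally, $F_J$ increases with $y$, and $\|A_\rho f^\kappa_t\|^2\le E_BF_J(\ln\rho^{-1})$ by Jensen's inequality. This proves (12).

When $\sqrt\kappa>\ell$, the smoothing has to come from diffusion. Let $\mathcal S$ be the solution operator for the last unit of time, and put $V_1=\int_0^1U\,dt$ over that interval. A solution $h$ of the adjoint equation satisfies $2\kappa\int\|\nabla h\|^2dt\le\|h_0\|^2$ and $\partial_t\|\nabla h\|\le U\|\nabla h\|$. Hence $\|\nabla\mathcal S^*\|\le e^{V_1}\kappa^{-1/2}$. By duality,

$$\|\mathcal Sg\|\le\|A_\rho g\|+\rho\,e^{V_1}\kappa^{-1/2}\|g\|,\qquad\|\mathcal Sg\|\le e^{V_1}\kappa^{-1/2}\|g\|_{-1}. \tag{18}$$

Take $K=\max(4/\gamma,2/\lambda)$. For $(1+\eta)n/\lambda\le t\le Kn$, we use (12) at age $t-1$ or $t$, with a smaller $\eta$ and with $\rho\le e^{-n-ct}$. Together with the first inequality in (18), this gives

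$$\langle|A_\ell f^\kappa_t|^2\rangle\le C\mathcal E(t)+C\mathcal E(t-1)+C\,{\rm Prob}(V_1>ct/2).$$

The last probability is at most $p(ct/2\Gamma)$.

For $t\ge Kn$ we use (5), together with either $\|A_\ell g\|\le\ell^{-1}\|g\|_{-1}$ or the second inequality in (18). This bounds the same average by $Ce^{2n-3\gamma t/4}+C\,{\rm Prob}(V_1>\gamma t/8)$, whose integral is $O(1)$. Thus, for each $\eta\in(0,1)$,

$$\int_{(1+\eta)n/\lambda}^\infty\langle|A_\ell f^\kappa_t|^2\rangle\,dt=\begin{cases}o(n)&\text{under (A), (B)},\\ O(1)&\text{under (A)–(C)}.\end{cases} \tag{19}$$

## Reduction of the nonlinear problem to the matrix $W$

Consider a noiseless trajectory $x_j=X_{j\tau}(x)$ all of whose pairs of blocks are good. Let $W_{i,j}$ be its Jacobian from $i\tau$ to $j\tau$, and let $\|\cdot\|_2$ be the Hilbert–Schmidt norm.

By (11), a vector that does not shrink in one block grows by at least $e^{(\lambda-\varepsilon)\tau}$ in the next. The two orthonormal vectors at $45^\circ$ to the most stretched direction of the first block both grow by this factor in that block, by (6). They therefore do so in every block. The same argument applies to the inverse matrices. Hence

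$$e^{(\lambda-\varepsilon)\tau}\le\frac{\|W_{i,j+1}\|_2}{\|W_{i,j}\|_2},\ \frac{\|W_{i-1,j}\|_2}{\|W_{i,j}\|_2}\le e^{(\lambda+\varepsilon)\tau}. \tag{20}$$

Take a second trajectory, with $\sqrt\kappa\le\rho$, with $b\le\Lambda$ in every block, and with initial separation $|d_0|\le\Lambda\rho$. Let $d_j$ be its separation at time $j\tau$. Let $\xi_j$ be the linearized separation, obtained by dropping $r$ in (10), and put $w_j=\rho\|W_{0,j}\|_2$. We claim that

$$|\xi_j|\le2\Lambda^2w_j,\qquad|d_j-\xi_j|\le\Lambda^5w_j^2\qquad\text{as long as }w_j\le\Lambda^{-3}. \tag{21}$$

The first bound follows by summing the terms $\zeta$ with the help of (20). For the second, suppose it holds for all $i<j$. Then $|d_i|\le3\Lambda^2w_i$, and so $|r_i|\le16\Lambda^5w_i^2$. By (20),

$$|d_j-\xi_j|\le\sum_{i<j}\|W_{i+1,j}\|\,|r_i|\le C\Lambda^5w_j^2\sum_{q\ge1}e^{-(\lambda-3\varepsilon)q\tau}\le\Lambda^5w_j^2,$$

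which closes the induction. One more application of (b) shows that

$$w_j\le\Lambda^{-4}\ \Longrightarrow\ \text{the two trajectories stay within }4/\Lambda\text{ up to time }(j+1)\tau. \tag{22}$$

We can now prove (7). Take $\rho=e^{-n}$ and $d_0=\ell v$, and let $\tau$ be a small fixed fraction of $n$. The number of blocks up to time $n/\lambda$ is bounded, so all their pairs are good with probability tending to one. If $\varepsilon$ and the fraction are small enough, then $w_j\le\Lambda^{-4}$ for $j\tau\le(1-\eta)n/\lambda$.

By (22), $\langle|A_\ell f^\kappa_t-f_t|^2\rangle\to0$ uniformly for $t\le(1-\eta)n/\lambda$. The ages between $(1-\eta)n/\lambda$ and $(1+\eta)n/\lambda$ contribute $O(\eta n)$ to (7), and (19) covers the rest. Letting $\eta\to0$ proves (7).

For $t\le Kn$ we used (5) only at $\kappa=0$. So exponential mixing without diffusion already implies that a smooth blob loses its variance abruptly, at the time $(1+o(1))\ln(1/\kappa)/2\lambda$.

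To prove (9), take $\tau=n^\delta$ with $\delta<1$, and put $t_+=1.1\,n/\lambda$. Call a quantity *negligible* if it decays faster than any power of $n$. By (C), this applies to $1/\Lambda$, to $p(\tau)$, and to $\mathcal E(s)$ for $s\ge\tau$.

Ages above $t_+$ contribute $O(1)$ to $\langle Q\rangle$, by (19). They also contribute $O(1)$ to $\langle T\rangle$, since ${\rm Prob}(T>t)\le p(t/2)$ for such $t$. After discarding a set of negligible probability, we may assume that all pairs of blocks up to $t_++2\tau$ are good for $x$.

Keep $\rho=e^{-n}$, and let $j_*$ be the first index with $w_j\ge1$. By (20) and (a),

$$|T-j_*\tau|\le C\tau,\qquad\|W_t\|\ge e^n\quad\text{for }T+C\tau\le t\le t_+. \tag{23}$$

For an age $t\in[j\tau,(j+1)\tau)$ put $m=j-j_*$, and let $m_0$ be a large constant. If $m\le-m_0$, then (22) gives $A_\ell f^\kappa_t(x)=\phi(X_t(x))$ up to a negligible error. The ages with $|m|<m_0$ contribute $O(\tau)$. It remains to show that $A_\ell f_t^\kappa(x)$ is negligible in mean square when $m\ge m_0$ and $t\le t_+$. We do this by comparing the blob with a much younger one, to which (12) applies.

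Put $\mu=\lambda m\tau$, $i=j_*-3m$ and $l=j_*-2m$. For small $\varepsilon$ we have $\mu\le0.12\,n$ and $i\ge1$. The signs $\lesssim$ and $\approx$ will hide factors $\Lambda^Ce^{C\varepsilon m\tau}$ with absolute $C$. We choose $\varepsilon$ and $m_0$ so that these factors are below $e^{\mu/10}$. By (20),

$$w_i\approx e^{-3\mu},\qquad w_l\approx e^{-2\mu},\qquad R\equiv\|W_{i,l}\|\approx e^{\mu}.$$

Write the singular value decomposition as $W_{i,l}=R\,\mathbf e\,\mathbf e'^T+R^{-1}\mathbf e^\perp\mathbf e'^{\perp T}$. The noise received between $i\tau$ and $l\tau$ adds to $\xi_l$ a term $\lesssim e^{-n+\mu}\le e^{-4\mu}$. The second singular direction adds $R^{-1}|\xi_i|\lesssim e^{-4\mu}$. Therefore (21) gives

$$|d_l-R\,(\mathbf e'\cdot\xi_i)\,\mathbf e|\lesssim e^{-4\mu}. \tag{24}$$

For fixed $u$ and $x$, the vector

$$\xi_i=W_{0,i}\Big(\ell v+\sqrt{2\kappa}\int_0^{i\tau}W_s^{-1}dB\Big)$$

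is centered Gaussian. Let $\rho'$ be the standard deviation of $\mathbf e'\cdot\xi_i$. By (20), $\rho'\lesssim w_i$.

For a lower bound, note that the covariance of the bracket is at least $\Lambda^{-2}e^{-2n}$, as one sees from $\ell v$ and the first block alone. Also $\|W_{0,l}\|\le R\,|W_{0,i}^T\mathbf e'|+R^{-1}\|W_{0,i}\|$, which gives $e^{-n}|W_{0,i}^T\mathbf e'|\gtrsim e^{-3\mu}$. Thus $\rho'\approx e^{-3\mu}$.

Define a standard Gaussian vector $z$ by $\mathbf e'\cdot z=\mathbf e'\cdot\xi_i/\rho'$, with an independent second component. Start a noiseless trajectory from $x_i+\rho'z$ at time $i\tau$. By (21), with $\rho'$ in place of $\rho$, its separation from $x_l$ also satisfies (24). At time $l\tau$ it is therefore within a distance $\lesssim e^{-4\mu}$ of the point $x'=X^\kappa_{l\tau}(x+\ell v)$.

For each fixed $l$, the pair $(u,x')$ has the same law as $(u,x)$. So all pairs of blocks are good for the noiseless trajectory issuing from $x'$, except with a total probability at most $n^2p(\tau)$. The events $|v|>\Lambda$, $|z|>\Lambda$ and $b>\Lambda$ are negligible as well.

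We apply (22) around this last trajectory, with $\rho=e^{-7\mu/2}\ge\sqrt\kappa$. Only $3m$ full blocks remain before time $t$, so $w\lesssim e^{-\mu/2}$ and hence $w\le\Lambda^{-4}$. Consequently $X^\kappa_t(x+\ell v)$ and $X_{i\tau,t}(x_i+\rho'z)$ differ by at most $8/\Lambda$. Averaging over $v$, $B$ and $z$, we find

$$A_\ell f^\kappa_t(x)=A_{\rho'}g(x_i)+\text{negligible in mean square},\qquad g=\phi\circ X_{i\tau,t}. \tag{25}$$

The blob $g$ has age $s=t-i\tau\ge4m\tau$, so that $\rho_s\equiv e^{-7\lambda s/8}\le\rho'$. Gaussian smoothings form a semigroup. Hence $|A_{\rho'}g|\le\mathcal M(A_{\rho_s}g)$, where $\mathcal Mh=\sup_\rho A_\rho|h|$. The operator $\mathcal M$ is bounded on $L^2$ by the Hardy–Littlewood maximal theorem.

For each fixed $i$ the point $x_i$ is uniformly distributed. By (12) with $\eta=1/8$, the mean square of $\mathcal M(A_{\rho_s}g)(x_i)$ is then at most $C\mathcal E(s)$. Summing over the at most $n$ values of $i$ leaves a negligible quantity. This proves (9).

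## Gaussianity of the passive scalar statistics

By (7) and the Itô isometry, $A_\ell\omega$ differs by $o(\sqrt n)$ in root mean square from

$$\tilde\omega(x)=\sum_\alpha\int_0^{n/\lambda}\phi_\alpha(X_t(x))\,d\beta_\alpha(t).$$

For a given flow, $\tilde\omega$ is a Gaussian field with covariance $\mathcal C(x,x')=\sum_\alpha\int_0^{n/\lambda}f_{\alpha,t}(x)f_{\alpha,t}(x')\,dt$.

For smooth $\psi,\psi'$ with zero mean, area preservation and (5) give

$$\Big\langle\Big(\int\psi(X_t)\,\psi'(X_{t'})\,dx\Big)^2\Big\rangle\le Ce^{-\gamma|t-t'|}.$$

Applying this to $P-P_2$ and to the $\phi_\alpha$, we obtain, for independent uniform points $x$ and $x'$,

$$\big\langle(\mathcal C(x,x)-P_2n/\lambda)^2\big\rangle=O(n),\qquad\langle\mathcal C(x,x')^2\rangle=O(n). \tag{26}$$

By (7), $\langle(\sqrt Q-\sqrt{\mathcal C(x,x)})^2\rangle=o(n)$. The first formula in (8) follows.

For the second formula, use $\langle Q\rangle=\sum_ke^{-\ell^2k^2}\langle|\omega_k|^2\rangle$. The choice $\ell=1/(N\ln N)$ gives the upper bound. The choice $\ell=N^{\eta-1}$ gives the lower bound as $\eta\to0$, because the modes $|k|>N$ then contribute $O(e^{-N^{2\eta}/2}\ln N)$.

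The characteristic function of the histogram of $\tilde\omega$ is

$$\chi(s)=\int\exp\Big[is\,\tilde\omega(x)/\sqrt{P_2n/\lambda}\Big]dx.$$

Averaging first over the source and then using (26), we get $\langle\chi\rangle\to e^{-s^2/2}$ and $\langle|\chi|^2\rangle\to e^{-s^2}$. So $\chi(s)\to e^{-s^2/2}$ in probability. The same holds for $A_\ell\omega$, which completes the proof of **I**.

For constant $P$, (9) says that $Q=P_2T$ up to an error $O(n^\delta)$, and we may take $\delta<1/2$. Let $t=n/\lambda+a\sqrt n$. By (23),

$${\rm Prob}(\|W_t\|\ge e^n)\le{\rm Prob}(T\le t)\le{\rm Prob}(\|W_{t+C\tau}\|\ge e^n)+o(1).$$

Both sides are determined by the limit law of $\ln\|W_t\|$. They show that $(T-n/\lambda)/\sqrt n$ is asymptotically Gaussian with variance $\Delta/\lambda^3$. This proves **III**.

We now check the assumptions for the 2D Navier–Stokes equations at any fixed viscosity. The force is white in time, with Fourier amplitudes decaying as a sufficiently high power of $|k|$, as in [15–17]. The velocity then lies in a Sobolev space $\mathbf H\subset C^3$. We use four known facts.

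1. There is a unique stationary law. The weight $V=(1+\|u\|_{\mathbf H}^2)^{a_1}\exp(a_2\|{\rm curl}\,u\|^2)$ is integrable for all $a_1$ and small $a_2$ [16].
2. The Lyapunov exponent is nonrandom and positive [15].
3. A blob satisfies $\|f^\kappa_t\|_{-1}\le D_\kappa e^{-\gamma't}\|\phi\|_{H^1}$ with $\gamma'>0$. The mean of $D_\kappa^2$, given the initial velocity, is at most $CV$, uniformly in small $\kappa\ge0$ [17].
4. Let $Y_t=(u_t,x_t,\mathbf e_t)$ be the Markov process formed by the velocity, a fluid particle and the direction of a line element. It is geometrically ergodic [16,17]: for large $a_1$, all small $a_2$ and continuous $h$,

$$|E_Yh(Y_t)-\bar h|\le Ce^{-ct}\,V(u)\,\sup|h/V|,$$

where $\bar h$ is the stationary mean.

The first three facts give (A) and (B). For (C), take $h=U$ or $h=\mathbf e\cdot(\nabla u)\mathbf e$, and put $\hat h(Y)=\int_0^\infty(E_Yh(Y_t)-\bar h)\,dt$. Then $|\hat h|\le CV$, and

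$$\int_0^t(h-\bar h)\,ds+\hat h(Y_t)-\hat h(Y_0)$$

is a martingale. Since $a_2$ may be taken arbitrarily small, its unit increments have bounded moments of any order $q$. Burkholder's inequality gives $\langle|\int_0^t(h-\bar h)\,ds|^q\rangle\le Ct^{q/2}$. The martingale central limit theorem gives a Gaussian limit after division by $\sqrt t$.

For the second choice of $h$, the integral $\int_0^th\,ds$ is the logarithm of the stretching of the line element. Choose its initial direction uniformly and independently of the flow. This logarithm then differs from the logarithm of the Jacobian norm by at most $|\ln|\cos\vartheta||$, with $\vartheta$ uniform, and this difference has all moments. The forward and backward Jacobians have equal norms.

Thus (C) and the Gaussian limit required in **III** both hold. Here $\Delta$ is twice the time integral of the stationary autocovariance of $\mathbf e\cdot(\nabla u)\mathbf e$.

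At $\kappa=0$, the first condition in (6) was used only through the bound (a). For a smooth velocity that is white in time, this bound follows from the moment estimates of [18] and the independence of increments. The proofs at $\kappa=0$ therefore cover such fields too, when the remaining assumptions hold.

We have not treated the far tails of the distribution or dimensions above two. For the Navier–Stokes flow we have neither computed $\lambda$ and $\Delta$ nor shown that $\Delta>0$.

When $\Delta>0$, statement **III** means that, in the sense of convergence in distribution,

$$\mathcal P(Q)\simeq\sqrt{\frac{\lambda^3}{2\pi\Delta P_2^2\,n}}\ \exp\Big[-\frac{\lambda^3\,(Q-P_2n/\lambda)^2}{2\Delta P_2^2\,n}\Big]. \tag{27}$$

At $\lambda=\Delta=D$ this is the central peak of the distribution found in [2] for a linear, delta-correlated strain.
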